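\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\def\E{\mathbf{E}}
\def\Pr{\mathbf{Pr}}
\def\whp{\textbf{whp}}
\def\e{\varepsilon}
\def\D{\Delta}
\def\s{\sigma}
\def\cG{\mathcal{G}}
\def\cK{\mathcal{K}}
\DeclareMathOperator{\lk}{lk}

\title{Hamilton Spheres in Random Uniform Hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A Hamilton $d$-sphere in a $(d+1)$-uniform hypergraph is a set of edges that triangulates the $d$-dimensional sphere and covers every vertex. For $d=3$, $d=4$ and every $d\ge14$ we prove that Hamilton $d$-spheres appear in the random hypergraph $H_{n,p;d+1}$ at the sharp threshold
$$
p=\left(\frac{e\,d^d}{(d+1)^{d+1}\,n}\right)^{1/d}.
$$
For $5\le d\le 13$ we obtain the same upper bound and the lower bound $n^{-6/(5d)}$. The main ingredient is a new estimate for the number of triangulated spheres.
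\end{abstract}

\section{Introduction}
Much has been learned about Hamilton cycles in random hypergraphs since Dudek and Frieze \cite{DF} located the threshold for loose cycles and pointed out how little was known for other notions of Hamiltonicity. Narayanan and Schacht \cite{NS} found the sharp threshold when consecutive edges share at least two vertices. For loose cycles, Frieze and P\'erez-Gim\'enez \cite{FP} obtained the sharp threshold and Le\'on and Liu \cite{LL} the hitting time. All of these cycles come from a cyclic ordering of the vertices. A Hamilton cycle in a graph is also a spanning triangulation of the circle, and this description leads to a different generalization, see, e.g., \cite{GHMN,LT}.

Let $H_{n,p;k}$ be the hypergraph on $[n]$ that contains each $k$-set independently with probability $p$. A \emph{Hamilton $d$-sphere} in a $(d+1)$-uniform hypergraph is a set of edges that are the facets of a simplicial complex which is homeomorphic to $S^d$ and uses every vertex. The case $d=2$ is settled.

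\begin{theorem}[Luria and Tessler \cite{LT}]\label{thLT}
The sharp threshold for a Hamilton $2$-sphere in $H_{n,p;3}$ is $p=(27e/(256n))^{1/2}$.
\end{theorem}

As far as we know, even the exponent of the threshold has been open in every dimension $d\ge3$. Put
$$
\gamma=\frac{(d+1)^{d+1}}{d^d},\qquad p^*=\Big(\frac{e}{\gamma n}\Big)^{1/d},\qquad
\beta=\begin{cases}1/d& d\in\{3,4\}\text{ or }d\ge14,\\ 6/(5d)&5\le d\le13.\end{cases}
$$
Our main result is the following.

\begin{theorem}\label{th1}
Fix $d\ge3$ and $\e>0$.
\begin{enumerate}
\item[(a)] If $p\ge(1+\e)p^*$, then \whp\footnote{We write \whp\ for ``with probability tending to $1$ as $n\to\infty$''.} $H_{n,p;d+1}$ contains a Hamilton $d$-sphere.
\item[(b)] If $d\in\{3,4\}$ or $d\ge14$, and $p\le(1-\e)p^*$, then \whp\ it contains none.
\item[(c)] If $5\le d\le13$ and $p\le n^{-6/(5d)}$, then \whp\ it contains none.
\end{enumerate}
\end{theorem}

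The difficult direction is the lower bound. All $2$-spheres on $n$ vertices have the same number of facets, and Tutte \cite{Tu} counted them. For $d\ge3$ the number $N$ of facets ranges from about $dn$ to order $n^{\lceil d/2\rceil}$, and no good count is available. Gromov \cite{Gr} asked whether there are only exponentially many $d$-spheres with $N$ facets. Exponential bounds hold for locally constructible spheres \cite{DJ,BZ}. In the related setting of coloured triangulations, Chapuy and Perarnau \cite{CP} showed that there are $2^{O(N)}N^{N/6}$ triangulated $3$-manifolds. We prove the following bounds.

\begin{theorem}\label{thcount}
For $d\ge3$ there is a constant $C$ such that at most $C^Nn^{\beta N+d+1}$ triangulations of $S^d$ have $N$ facets and all their vertices in $[n]$. The number of isomorphism types with $N$ facets is at most $C^NN^{\beta N}$, and at most $C^NN^{N/10}$ if $d\in\{3,4\}$.
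\end{theorem}

Stacked spheres show that the exponent $1/d$ in the first bound cannot be lowered.

We reduce every sphere to irreducible pieces by operations that go back to Walkup \cite{Wa}, and we encode these operations in the manner of Sleator, Tarjan and Thurston \cite{STT}. The pieces are then encoded with the help of a random ordering of their vertices. For $d\le4$ we count components of lower links, an invariant that was used for face numbers and fundamental groups in \cite{BD,BDSS,MN}. For $d\ge5$ we count facets with few lower neighbours in an acyclic orientation, as in Kalai \cite{Ka}, and we use an inequality of Chiba and Nishizeki \cite{CN} for planar graphs. Part (a) is a second moment calculation.

\section{Proof of Theorem \ref{th1}}
Fix $d\ge3$. We may assume that $\e$ is small. The letter $C$ stands for constants that depend only on $d$ and $\e$ and may change from line to line. Faces with $d+1$, $d$ and $d-1$ vertices are called \emph{facets}, \emph{ridges} and \emph{hinges}. We write $F-u+x$ for $(F\setminus\{u\})\cup\{x\}$, $\partial X$ for the complex of proper subsets of $X$, and $*$ for the join. A complex is \emph{rooted} by choosing a facet and an ordering of its vertices.

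\subsection{Existence}
To \emph{stack} a new vertex $z$ on a facet $F$ is to replace $F$ by $z*\partial F$. A \emph{stacked sphere} is obtained from the boundary of a $(d+1)$-simplex by repeated stacking. Its \emph{nodes} are the $(d+2)$-cliques of its graph. They form a tree, in which two nodes are adjacent if they share $d+1$ vertices. The facets are the $(d+1)$-sets that lie in exactly one node. Rooted stacked spheres with $j$ nodes correspond to $(d+1)$-ary trees, so they have $\frac1{dj+1}\binom{(d+1)j}{j}=\gamma^{j-o(j)}$ isomorphism types.

Let $L$ be a large constant. In each rooted stacked sphere with $L-d-1$ nodes choose a facet other than the root, and stack $d+1$ times, starting there, so that the new vertices form a facet. We call the result a \emph{gadget}, the root its \emph{entrance}, and the new facet its \emph{exit}. Number its vertices $1,\dots,L+d+1$, with the entrance first and the exit last. The set $\cG$ of gadgets has size $\gamma^{L-o(L)}$. No isomorphism between two different gadgets preserves both the ordered entrance and the exit.

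Write $n=d+1+hL+r$ with $L\le r<2L$. Take a sequence of $h$ gadgets, followed by one fixed gadget with $r$ nodes. Identify each exit with the next entrance and delete these shared facets. This gives a stacked sphere of bounded degree on $n$ \emph{positions}. Labelling the positions by a permutation of $[n]$ gives a \emph{chain}. In a \emph{random chain} the $h$ gadgets and the permutation are independent and uniform.

\begin{lemma}\label{overlap}
Let $p=(1+\e)p^*$ and let $L$ be large enough. If $\D$ is any chain and $\D'$ is a random chain, then $\E\,p^{-|\D\cap\D'|}\le1+o(1)$, where $|\D\cap\D'|$ is the number of common facets.
\end{lemma}

Let $Z$ count the pairs (sequence of gadgets, permutation) whose chain lies in $H_{n,p;d+1}$. All chains have the same number of facets, so Lemma \ref{overlap} gives $\E Z^2\le(1+o(1))(\E Z)^2$. Part (a) follows from Chebyshev's inequality and monotonicity.

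\subsection{Non-existence}
We prove (b), (c) and Theorem \ref{thcount} for a larger class. From now on a \emph{sphere} is a $d$-dimensional simplicial complex in which the link of each face with $j\ge0$ vertices has the $\mathbb Z_2$-homology of $S^{d-j}$. Every triangulation of $S^d$ has this property. We use the following standard facts.
\begin{itemize}
\item Links are spheres of lower dimension, and spheres of dimension at most two are triangulations of topological spheres.
\item Each ridge lies in two facets, and any two facets are joined by a sequence of facets in which consecutive ones share a ridge. Hence no sphere properly contains another of the same dimension, and a rooted sphere has no non-trivial automorphism.
\item A \emph{missing facet} of $\D$ is a $(d+1)$-set $X\notin\D$ with $\partial X\subseteq\D$. It splits $\D$ as a connected sum, along $X$, of two spheres with fewer vertices.
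\item If $\lk\s=\partial I$ and $I\notin\D$, then replacing $\s*\partial I$ by $\partial\s*I$ gives another sphere. This is a \emph{flip}.
\end{itemize}
We call a flip \emph{reducing} if $|I|>|\s|\ge2$. It keeps the vertex set and lowers the number of facets by $|I|-|\s|$. A sphere is \emph{irreducible} if it is not the boundary of a simplex, has no missing facet, and has no reducing flip. Our main auxiliary result is the following.

\begin{theorem}\label{thirr}
There is a constant $\lambda<\beta$ such that at most $C^Nn^{\lambda N+d+1-2\beta}$ irreducible spheres have $N$ facets and all their vertices in $[n]$.
\end{theorem}

Given a sphere $\D$, split along missing facets and apply reducing flips for as long as possible. The process stops with a collection of \emph{pieces}, each of which is irreducible or the boundary of a simplex. Read backwards, it assembles $\D$ from the pieces by connected sums and inverse flips. A sum consumes two facets. An inverse flip consumes the $|\s|$ facets of $\partial\s*I$ and creates the $|I|$ facets of $\s*\partial I$. We call one of its consumed facets \emph{principal}. The others are \emph{secondary}, and we mark the face $I$ in each of them.

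The pieces and the inverse flips are the \emph{blocks}. The \emph{ports} of a piece are its facets. The ports of an inverse flip are the facets that it creates, together with a copy of its principal facet. Each sum joins two ports, and each inverse flip joins its copy of the principal facet to the port where that facet was created. Every join comes with a bijection between the vertices of the two ports. By induction along the assembly, the blocks and joins form a tree. The \emph{diagram} of $\D$ consists of this tree, the isomorphism types of the blocks, the bijections and the marks. It does not record the order of the operations.

\begin{lemma}\label{diagram}
The diagram determines $\D$ up to isomorphism.
\end{lemma}

Let $p_0=(1-\e/2)p^*$ in case (b) and $p_0=2n^{-\beta}$ in case (c). Give a sphere with $m$ vertices and $N$ facets the weight
$$
w(\D)=(n/e)^{m-d-1}p_0^{N-2}.
$$
We show that for large $n$
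\begin{equation}\label{total}
\sum_\D w(\D)\le2,
\end{equation}
where the sum is over the isomorphism types of rooted spheres with at most $n$ vertices.

The weight is multiplicative under connected sums, and an inverse flip multiplies it by at most $p_0$. Put $\eta=p_0^{1/(d+1)}$. Then $w(\D)$ is at most the product of the weights of the pieces, times a factor $\eta$ for each inverse flip and each secondary facet.

Explore the diagram from the root facet of $\D$. Each block is entered through a port with ordered vertices. This roots the block, and so fixes an ordering of its other ports and of their vertices. Each of those ports is a facet of $\D$, or is secondary with one of at most $2^{d+1}$ marks, or leads to a further block. There are three kinds of blocks.
\begin{itemize}
\item The boundary of a simplex has one rooted type, $d+1$ further ports, and weight $x=np_0^d/e\le(1-\e/2)/\gamma$.
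\item An inverse flip has at most $C$ rooted types, at most $d$ further ports, and weight $\eta$.
\item An irreducible sphere with $N$ facets has $N-1$ further ports. A rooted type with $m$ vertices has at least $(n/e)^m$ labellings in $[n]$. By Theorem \ref{thirr}, the total weight of these types is therefore
$$
W_N\le C^Nn^{\lambda N-2\beta}p_0^{N-2}\le C^Nn^{-(\beta-\lambda)N}.
$$
\end{itemize}
Let $y_j$ be the total weight of all structures of depth at most $j$ that can hang from a port. Then $y_0\le1+2^{d+1}\eta$ and
$$
y_{j+1}\le1+2^{d+1}\eta+xy_j^{d+1}+C\eta y_j^d+\sum_NW_Ny_j^{N-1}.
$$
Since $(1+1/d)^{d+1}=\gamma/d$, the right side is at most $1+(1-\e/2)/d+o(1)$ whenever $y_j\le1+1/d$. So $y_j\le1+1/d$ for all $j$, and \eqref{total} follows from Lemma \ref{diagram}.

In both (b) and (c) we have $p\le(1-\e/2)p_0$. A sphere on $n$ vertices has at least $n/(d+1)$ facets. By \eqref{total}, the expected number of Hamilton spheres is at most
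$$
2\,n!\,(n/e)^{d+1-n}(1-\e/2)^{n/(d+1)}=o(1).
$$
This proves Theorem \ref{th1}.

A type with $m\le(d+1)N$ vertices has at most $n^m$ labellings, so \eqref{total} also gives the first bound of Theorem \ref{thcount}. Taking $n=(d+1)N$ gives the second. The third is contained in Lemma \ref{lowdim} below.

\section{Auxiliary results}

\subsection{Opposite vertices}
For a facet $F$ and $u\in F$, let $F-u+x$ be the other facet on the ridge $F-u$. We say that $x$ is \emph{opposite} to $u$. Partition $F$ into \emph{classes} according to the opposite vertex. If $A$ is a class with opposite vertex $x$, then $\lk(F\setminus A)$ contains $\partial(A+x)$, and hence
\begin{equation}\label{class}
\lk(F\setminus A)=\partial(A+x).
\end{equation}
Conversely, if $\lk\s=\partial(A+x)$, then $A$ lies within one class of the facet $\s\cup A$.

\begin{lemma}\label{classes}
In an irreducible sphere every class has at most $d-2$ vertices, and every facet has at least three classes.
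\end{lemma}
\begin{proof}
Let $A$ be a class of $F$ with opposite vertex $x$, and put $I=A+x$. If $|A|=d+1$, then $\D$ is the boundary of a simplex. If $|A|=d$, then either $I$ is a missing facet, or it is a facet and $\D$ is again the boundary of a simplex.

Suppose that $|A|=d-1$ and $F\setminus A=\{u,v\}$. There is no reducing flip, so $I\in\D$. Then $\partial(I+u)\subseteq\D$, and so $I+u$ is a facet. In this facet $v$ is opposite to every vertex of $I$. This gives a class with at least $d$ vertices, which we have excluded.

Finally suppose that $F$ has only two classes $A,B$, with opposite vertices $x,y$ and $|A|\le|B|$. Then $|A|\ge3$. By \eqref{class}, $\lk B=\partial(A+x)$ does not contain $y$, so $B+y\notin\D$. Since $\lk A=\partial(B+y)$, there is a reducing flip.
\end{proof}

\subsection{Dimensions three and four}
Let $P$ be a triangulation of $S^2$ with $m_P$ vertices. Keep each vertex independently with probability $t$, and let $1+\phi_P(t)$ be the expected number of components of the induced graph. The next lemma is a form of an inequality of Burton, Datta, Singh and Spreer \cite{BDSS}.

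\begin{lemma}\label{planar}
We have $\phi_P(t)\le((m_P-3)t-1)(1-t)^3$. If $P$ has no vertex of degree three, then the inequality is strict for all $t<1$ sufficiently close to $1$.
\end{lemma}
\begin{proof}
Equality holds for the tetrahedron. Any other $P$ has an edge $vv'$ whose ends have exactly two common neighbours $a,b$, and contracting it gives a triangulation $P'$. Condition on all vertices other than $v,v'$. Let $A$ and $B$ be the sets of components adjacent to $v$ and to $v'$. The conditional expectations for $P$ and $P'$ differ by
$$
t(1-t)(2-|A|-|B|)+(t^2-t)(1-|A\cup B|)=t(1-t)(1-|A\cap B|).
$$
This is positive only if $a$ and $b$ are both absent. Hence $\phi_P\le\phi_{P'}+t(1-t)^3$, and the inequality follows by induction.

Now suppose that $P$ has no vertex of degree three, and let $s$ be its number of separating triangles. These are its only cuts with at most three vertices, and each leaves two components. So $\phi_P(t)=s(1-t)^3+O((1-t)^4)$. Cutting along them gives $s+1$ triangulations whose orders $m_i$ satisfy $\sum(m_i-3)=m_P-3$. They are not all tetrahedra, so $s<m_P-4$.
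\end{proof}

Let $\delta(P)\ge0$ be the integral over $[0,1]$ of the difference between the two sides in Lemma \ref{planar}. For a $d$-dimensional sphere with $m$ vertices and $N$ facets put
$$
g=N-dm+(d+2)(d-1).
$$
Note that $g\le N$. Let $f_i$ be the number of $i$-dimensional faces. Euler's formula, applied to the sphere and to its two-dimensional links, gives
\begin{equation}\label{DS}
f_1=m+N\quad(d=3),\qquad f_1=3m+N/2-6,\quad f_2=2m+2N-4\quad(d=4).
\end{equation}
In both cases $N\le m^2$.

\begin{lemma}\label{lowdim}
Let $d\in\{3,4\}$. There are at most $C^NN^{g/10}$ isomorphism types of spheres with $m$ vertices and $N$ facets. Moreover, if $d=3$, then $g\ge10\sum_v\delta(\lk v)$.
\end{lemma}
\begin{proof}
For each face $\s$ with $d-2$ vertices, $P_\s=\lk\s$ is a triangulation of $S^2$ whose triangles represent facets of $\D$. The triangles around a vertex $w$ of $P_\s$ form a \emph{wheel}, which represents the facets containing the hinge $\s+w$. Suppose that we know the abstract triangulations $P_\s$ and the identifications between wheels that represent the same hinge. Then we know which triangles represent the same facet and how the facets are glued along ridges, so we know $\D$.

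Order the vertices of $\D$. Let $v$ be the last vertex of $\s$, and call a vertex $w$ of $P_\s$ \emph{early} if it precedes $v$. For early $w$ put $\s_w=\s-v+w$. The wheel of $w$ in $P_\s$ is to be identified with the wheel of $v$ in $P_{\s_w}$, and these identifications generate all the others. Each is determined by matching one triangle with its three vertices, once we know, for $d=4$, whether $w$ precedes the first vertex of $\s$.

Record the abstract triangulations $P_\s$, their early vertices, and these comparisons. For each component of the graph induced on the early vertices of $P_\s$, record the identification at just one of its vertices. We call these recorded identifications \emph{pointers}.

The remaining identifications can be deduced, by induction on $v$. Suppose that the one at $w$ is known, and that $ww'z$ is a triangle of $P_\s$ with $w'$ early. Then we can locate the corresponding triangle $vw'z$ of $P_{\s_w}$. It lies in a wheel of the hinge $\s_w+w'$. All vertices of this hinge precede $v$, so all of its wheels have already been identified. Hence we can locate the corresponding triangle $vwz$ of $P_{\s_{w'}}$, and this gives the identification at $w'$. This deduction uses only the record and earlier deductions, so the record determines $\D$.

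The same argument shows that the pointers join the $P_\s$ into a connected graph. Choose a spanning tree of it. If the early vertices of $P_\s$ induce $\kappa_\s$ components, then the number of pointers outside the tree is
$$
\pi=1+\sum_\s(\kappa_\s-1)\ge0.
$$
The $P_\s$ have at most $10N$ triangles in total, and there are at most $C^j$ rooted triangulations of $S^2$ with $j$ triangles \cite{Tu}. Root each $P_\s$ where the tree enters it. The triangulations, the marks on their vertices, the tree, and the ends of the other pointers can then be chosen in $C^N$ ways. These ends can be paired in at most $(CN)^\pi$ ways.

It remains to find an ordering with $\pi\le g/10$. Order the vertices by independent uniform numbers in $[0,1]$. The largest number in $\s$ has density $(d-2)t^{d-3}$. By Lemma \ref{planar} and \eqref{DS}, for $d=3$,
$$
\E\pi=1+\sum_v\Big(\frac{m_{P_v}-8}{20}-\delta(P_v)\Big)=1+\frac{f_1-4m}{10}-\sum_v\delta(P_v)=\frac g{10}-\sum_v\delta(P_v),
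$$
and for $d=4$,
$$
\E\pi\le1+\sum_\s\frac{m_{P_\s}-6}{30}=1+\frac{f_2-2f_1}{10}=\frac g{10}.
$$
Both assertions follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thirr} for $d\in\{3,4\}$]
We first show that there is a constant $c>0$ such that $g\ge cm$ for every irreducible sphere.

Let $d=3$, and assume that $g<m$. Then $f_1<5m$, so at least $m/2$ vertices have degree at most $20$. By Lemma \ref{classes}, no vertex link has a vertex of degree three. There are only finitely many such links with at most $20$ vertices, and each has $\delta>0$ by Lemma \ref{planar}. Now Lemma \ref{lowdim} gives $g\ge cm$.

Let $d=4$. Walkup \cite{Wa} proved that a triangulated closed connected $3$-manifold has $g\ge0$, with equality only for stacked spheres. A stacked vertex link would contain a vertex whose link is the boundary of a tetrahedron. This would give $\D$ a class with at least three vertices, contrary to Lemma \ref{classes}. So $g(\lk v)\ge1$ for all $v$, and by \eqref{DS},
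$$
m\le\sum_vg(\lk v)=5N-6f_1+10m=2g.
$$

In both cases $N\le dm+g$, and so $g\ge c'N$ for some constant $c'>0$. By Lemma \ref{lowdim} and the bound $N\le n^2$, at most $C^Nn^{m+g/5}$ spheres with $m$ vertices and $N$ facets are labelled in $[n]$. Finally,
$$
m+\frac g5=\frac Nd+d+1-\frac2d-\Big(\frac1d-\frac15\Big)g,
$$
so we may take $\lambda=1/d-c'(1/d-1/5)$ and sum over $m$.
\end{proof}

\subsection{Higher dimensions}
Let $d\ge5$. The \emph{degree} of a hinge is the number of facets that contain it, and this is also the number of vertices in its link. Order the hinges by degree, breaking ties arbitrarily. The \emph{top} hinge of a ridge is the last hinge that it contains. A pair $\{u,u'\}$ in a facet $F$ is \emph{heavy} if $u$ and $u'$ lie in different classes and $F-u-u'$ is the top hinge of both $F-u$ and $F-u'$. All other pairs are \emph{light}. Since a ridge has only one top hinge, the heavy pairs in $F$ are disjoint.

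\begin{lemma}\label{light}
The sum of $\deg(F-u-u')$ over all facets $F$ and all light pairs $\{u,u'\}\subseteq F$ is at most $CN$.
\end{lemma}
\begin{proof}
If $u$ and $u'$ lie in one class, then the degree is three. Otherwise $\tau=F-u-u'$ lies in a ridge $\rho\subset F$ whose top hinge is some $\tau'\ne\tau$. In the planar graph of $\lk(\tau\cap\tau')$, the ridge $\rho$ is an edge whose ends have degrees $\deg\tau\le\deg\tau'$. Each edge of each such link arises in this way at most twice, and these links have at most $CN$ edges in total. A planar graph with edge set $E$ has an orientation with out-degrees at most five. Hence $\sum_{xy\in E}\min(\deg x,\deg y)\le10|E|$, as in \cite{CN}.
\end{proof}

Fix an integer $T$ and give each vertex a \emph{height} in $[T]$. The height of a facet is the sum of the heights of its vertices. We call $u\in F$ a \emph{descent} of $F$ if its opposite vertex $x$ has strictly smaller height, and we then call $F-u+x$ a \emph{lower neighbour} of $F$. Define the \emph{cost}
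$$
c(F)=\begin{cases}2&\text{if $F$ has no descent},\\
1&\text{if $F$ has exactly one descent, or its descents form a heavy pair},\\
0&\text{otherwise.}\end{cases}
$$
If $c(F)=0$, then some two descents $u,u'$ form a light pair, because heavy pairs are disjoint. Choose such a pair and put $b(F)=\deg(F-u-u')$. Put $b(F)=0$ if $c(F)>0$.

\begin{lemma}\label{encode}
For fixed $T$ and $\lambda$, the number of spheres with $N$ facets and vertices in $[n]$ that admit heights with $\sum_Fc(F)\le\lambda N$ is at most $C^Nn^{\lambda N+d-1}$. Here $C$ may depend on $T$ and $\lambda$.
\end{lemma}
\begin{proof}
Let $G_t$ be the graph on the facets of height at most $t$ in which each facet is joined to its lower neighbours. Let $\cK_t(s,c,b)$ consist of all families $K$ of $s$ subsets of $[n]$ that form a component of $G_t$, with total cost $c$ and total $b$-value $b$, for some sphere and some of the choices made above. We prove by induction on $t$ that there are constants $C_t$ with
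\begin{equation}\label{ind}
|\cK_t(s,c,b)|\le C_t^{s+b}n^{c+d-1}.
\end{equation}
The set $\cK_t(s,c,b)$ is invariant under permutations of $[n]$, and each member has at most $\binom{d+1}2s$ hinges. So \eqref{ind} implies that the number of members with a \emph{prescribed} hinge is at most
\begin{equation}\label{pres}
|\cK_t(s,c,b)|\binom{d+1}2s\Big/\binom n{d-1}\le(CC_t)^{s+b}n^c.
\end{equation}

The graph $G_0$ is empty. If a component $K$ of $G_t$ has no facet of height less than $t$, then it is a single facet of cost $2$, and there are at most $n^{d+1}$ choices.

Otherwise $K$ consists of components $K_1,\dots,K_r$ of $G_{t-1}$, together with \emph{new} facets of height $t$, each of which has a lower neighbour. No two new facets are adjacent in $G_t$, and two lower neighbours of the same facet share a hinge. Hence there is a tree on $K_1,\dots,K_r$ in which adjacent components share a hinge. Number them in breadth-first order.

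There are $C^{s+b}$ choices for $r$, for the parameters $(s_i,c_i,b_i)$ of the $K_i$, and for the number of children attached at each successive hinge of each $K_i$. Choose $K_1$ using \eqref{ind}, and then choose $K_2,\dots,K_r$ in turn using \eqref{pres}. This gives at most $(CC_{t-1})^{s+b}n^{c_1+\dots+c_r+d-1}$ choices.

Each new facet $F$ is obtained by adding a vertex $u$ to a ridge $F-u$ of $\bigcup K_i$, and these ridges can be chosen in $C^s$ ways. If $c(F)=1$, we allow $n$ choices for $u$. If $c(F)=0$, we use its light pair of descents $\{u,u'\}$, and specify $u'$ in at most $d$ ways. The lower neighbour on the ridge $F-u'$ shows that $u$ already lies in the link of $F-u-u'$ in $\bigcup K_i$. That link has at most $b(F)$ vertices, so $u$ is given by an index that is at most $b(F)$. These indices sum to at most $b$, so there are at most $2^b$ choices for all of them. This proves \eqref{ind}.

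The components of $G_{(d+1)T}$ cover $\D$, and they are joined into a tree by common ridges. One more step of the same argument, with no new facets, therefore gives \eqref{ind} for whole spheres. By Lemma \ref{light} we have $b\le CN$, and it remains to sum over $b$ and $c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thirr} for $d\ge5$]
Let $\D$ be irreducible, and choose the heights independently and uniformly. Consider a facet $F$ with class sizes $a_1\le\dots\le a_q$, and put $\Pi=\prod_i(a_i+1)$. With probability $1-O(1/T)$ the vertices of $F$ and their opposite vertices have distinct heights. Condition on this event.

The sets $A+x$, where $A$ is a class and $x$ is its opposite vertex, are disjoint. So the numbers of descents in the classes are independent, and the $i$th is uniform on $\{0,\dots,a_i\}$. Thus $F$ has no descent with probability $1/\Pi$, and exactly one with probability $q/\Pi$. A given pair from classes $i\neq j$ is the set of descents with probability $1/(a_ia_j\Pi)$. Hence
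$$
\E\,c(F)\le\frac{2+q+\xi}{\Pi}+O(1/T),
$$
where $\xi$ is the sum of $1/(a_ia_j)$ over the heavy pairs in $F$.

Heavy pairs are disjoint, and $1/(a_ia_j)\le(1/a_i+1/a_j)/2$. Therefore $\xi\le q/2$. By Lemma \ref{classes} we have $q\ge3$ and $a_q\le d-2$. If $q=3$, then $a_2\ge2$. In that case the pairs that meet the first class contribute at most $1/a_2$ to $\xi$, and the other pairs at most $1/a_3$, so $\xi\le1$. For the class sizes $(1,2,d-2)$ and $(1,1,1,d-2)$ we maximize $\xi$ directly. The resulting bounds are shown below. The last two columns bound $d(2+q+\xi)/\Pi$.
\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{l|c|c|c|c}
class sizes&$2+q+\xi\le$&$\Pi\ge$&$d\ge5$&$d\ge14$\\\hline
$(1,2,d-2)$&$\frac{11}2+\frac1{2(d-2)}$&$6(d-1)$&$1.181$&$0.995$\\
other, $q=3$&$6$&$8(d-2)$, and $27$ if $d=5$&$1.125$&$0.875$\\
$(1,1,1,d-2)$&$7+\frac1{d-2}$&$8(d-1)$&$1.146$&$0.954$\\
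other, $q=4$&$8$&$12(d-2)$&$1.112$&$0.778$\\
$q\ge5$&$2+\frac{3q}2$&$2^{q-1}(d+3-q)$&$0.990$&$0.693$
\end{tabular}
\end{center}
In the last row the ratio is largest at $q=5$. In the second row the only case with $d=5$ is $(2,2,2)$. Apart from that case, each bound on $d(2+q+\xi)/\Pi$ decreases with $d$.

So for large $T$ there is a constant $\lambda<\beta$ such that $\E\,c(F)\le\lambda$ for every facet of every irreducible sphere. Some choice of heights then has $\sum_Fc(F)\le\lambda N$. The theorem follows from Lemma \ref{encode}, since $d-1\le d+1-2\beta$.
\end{proof}

\subsection{Diagrams (the proof of Lemma \ref{diagram})}
Regard a sphere as a collection of $d$-simplices whose ridges are glued in pairs. This gluing determines the sphere, because the facets at each vertex are connected through ridges containing that vertex. Sums and inverse flips make sense for arbitrary gluings. Each removes some simplices and changes the gluing only along their ridges.

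Consider two assemblies with the same initial gluing and the same diagram. We show by induction on the number of operations that they have the same result. Let $O$ be the first operation of the first assembly. We claim that $O$ consumes the same facets in the second assembly.

For a sum this is recorded in the diagram. Let $O$ be an inverse flip with principal facet $F$ and face $I$. In the first assembly it consumes $F$ and the initial neighbours of $F$ across the ridges that contain $I$. Each such neighbour $F'$ is therefore marked with $I$. In the second assembly $F$ and $F'$ remain adjacent until one of them is consumed. The operation that consumes it is an inverse flip at $I$, and so it consumes both. Since $F$ is the principal facet of $O$, this operation is $O$. This proves the claim.

Thus $O$ is available from the start of the second assembly, and no earlier operation consumes any of its facets. We may move $O$ to the front without changing the result, and then apply induction. \qed

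\subsection{Overlaps (the proof of Lemma \ref{overlap})}
Choose $L$ so that $(\gamma(1+\e)^{-d})^L\le|\cG|/2$. Split the common facets of $\D$ and $\D'$ into components, where two facets are adjacent if they share a vertex. Let $R$ be a component, with vertex set $W$, $v=|W|$ vertices and $s$ facets. A gadget of $\D'$ is \emph{full} if all its facets in $\D'$ belong to $R$, and \emph{partial} if some but not all of them do. Let $k$ be the number of partial gadgets. We first show that
\begin{equation}\label{sparse}
dv-s\ge(d+2)(d-1)+k.
\end{equation}

Start from two copies of a facet of $R$, and build $\D'$ one node at a time by stacking. At each stage consider $d$ times the number of vertices in $W$, minus the number of facets contained in $W$. Initially this quantity is $(d+2)(d-1)$.

Suppose that a node is created by stacking $z$ on $F$. Call it \emph{inner} if $F+z\subseteq W$, \emph{outer} if $z\notin W$ and $F\not\subseteq W$, and \emph{mixed} otherwise. Inner and outer nodes leave the quantity unchanged, while a mixed node increases it by at least one. No inner node is adjacent to an outer node, and an outer node contains no facet of $R$. So a partial gadget either has a mixed node, or has only inner nodes. In the second case it has a facet that is contained in $W$ but does not belong to $R$. This proves \eqref{sparse}.

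The gadgets that have a facet in $R$ form an interval. Call a gadget \emph{regular} if it is full and is not the fixed last gadget. The regular gadgets form at most $k+2$ runs of consecutive gadgets.

We claim the following. Given the length of a run and the label of one vertex in its first entrance or last exit, there are at most $C$ choices for all its gadgets and all their labels. Indeed, each gadget of the run is a subtree of the tree of nodes of $\D$, attached to the rest of that tree only through its entrance and exit. The tree of $\D$ has a path, its \emph{spine}, such that every edge off the spine cuts off fewer than $2L$ nodes. So every junction in the run that has at least two gadgets of the run on each side is an edge of the spine.

Since $\D$ has bounded degree, there are at most $C$ choices for the three gadgets nearest the given vertex. After that, each further junction is the unique edge of the spine that lies $L$ nodes further on. The three gadgets at the far end again have at most $C$ choices. Once the node sets are known, the ordering of the first entrance determines each gadget and its labels in turn. This proves the claim.

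A \emph{description} of $R$ specifies the interval, the runs, the members of $\cG$ used in the runs, the positions of the facets of $R$ in the other gadgets, and the labels of all $v$ vertices. Fix $k$ and the lengths of the runs. There are at most $n$ choices for the start of the interval, and at most $n$ choices for one label. Spreading out from that vertex, each of the at most $C(k+1)$ runs and remaining facets has at most $C$ choices. So at most $n^2C^{k+1}$ descriptions can occur.

Suppose that we are given descriptions of vertex-disjoint components. They hold simultaneously with probability at most the product of the numbers $|\cG|^{-i}(e/n)^v$, where $i$ is the number of regular gadgets in the component. We have $v\le(i+k+2)L+d+1$. By \eqref{sparse} and the choice of $L$,
$$
|\cG|^{-i}(e/n)^vp^{-s}\le|\cG|^{-i}\big(\gamma(1+\e)^{-d}\big)^vp^{(d+2)(d-1)+k}\le2^{-i}C^{k+1}p^{(d+2)(d-1)+k}.
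$$
Summing over the lengths of the runs contributes a factor of at most $2^{k+2}$. Therefore
$$
\E\,p^{-|\D\cap\D'|}\le\exp\Big\{Cn^2p^{(d+2)(d-1)}\sum_{k\ge0}(Cp)^k\Big\}=1+o(1),
$$
because $(d+2)(d-1)>2d$ for $d\ge3$. \qed

\section{Concluding remarks}
We have not determined the threshold for $5\le d\le13$, and we expect it to be $p^*$ there as well. The only missing ingredient is Theorem \ref{thirr} with $\beta=1/d$. For $10\le d\le13$ the loss comes entirely from facets with class sizes $(1,2,d-2)$.

Theorem \ref{thcount} bounds the number of isomorphism types of $d$-spheres by $N^{O(N/d)}$ times an exponential factor. Gromov's question, whether the exponential factor alone suffices, is not resolved by this.

\begin{thebibliography}{99}
\bibitem{BD} B. Bagchi and B. Datta, On stellated spheres and a tightness criterion for combinatorial manifolds, \emph{European J. Combin.} 36 (2014).
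\bibitem{BZ} B. Benedetti and G. M. Ziegler, On locally constructible spheres and balls, \emph{Acta Math.} 206 (2011).
\bibitem{BDSS} B. A. Burton, B. Datta, N. Singh and J. Spreer, Separation index of graphs and stacked 2-spheres, \emph{J. Combin. Theory Ser. A} 136 (2015).
\bibitem{CP} G. Chapuy and G. Perarnau, On the number of coloured triangulations of $d$-manifolds, \emph{Discrete Comput. Geom.} 65 (2021).
\bibitem{CN} N. Chiba and T. Nishizeki, Arboricity and subgraph listing algorithms, \emph{SIAM J. Comput.} 14 (1985).
\bibitem{DF} A. Dudek and A. Frieze, Loose Hamilton cycles in random uniform hypergraphs, \emph{Electron. J. Combin.} 18 (2011); arXiv:1006.1909.
\bibitem{DJ} B. Durhuus and T. Jonsson, Remarks on the entropy of 3-manifolds, \emph{Nuclear Phys. B} 445 (1995).
\bibitem{FP} A. Frieze and X. P\'erez-Gim\'enez, The threshold for loose Hamilton cycles in random hypergraphs, arXiv:2503.05121.
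\bibitem{GHMN} A. Georgakopoulos, J. Haslegrave, R. Montgomery and B. Narayanan, Spanning surfaces in 3-graphs, \emph{J. Eur. Math. Soc.} 24 (2022).
\bibitem{Gr} M. Gromov, Spaces and questions, \emph{Geom. Funct. Anal.}, Special Volume (2000).
\bibitem{Ka} G. Kalai, A simple way to tell a simple polytope from its graph, \emph{J. Combin. Theory Ser. A} 49 (1988).
\bibitem{LL} J. Le\'on and X. Liu, Hitting time for loose Hamilton cycles in the random hypergraph process, arXiv:2610.29894.
\bibitem{LT} Z. Luria and R. J. Tessler, A sharp threshold for spanning 2-spheres in random 2-complexes, \emph{Proc. Lond. Math. Soc.} 119 (2019).
\bibitem{MN} S. Murai and I. Novik, Face numbers and the fundamental group, \emph{Israel J. Math.} 222 (2017).
\bibitem{NS} B. Narayanan and M. Schacht, Sharp thresholds for nonlinear Hamiltonian cycles in hypergraphs, \emph{Random Structures Algorithms} 57 (2020).
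\bibitem{STT} D. D. Sleator, R. E. Tarjan and W. P. Thurston, Short encodings of evolving structures, \emph{SIAM J. Discrete Math.} 5 (1992).
\bibitem{Tu} W. T. Tutte, A census of planar triangulations, \emph{Canad. J. Math.} 14 (1962).
\bibitem{Wa} D. W. Walkup, The lower bound conjecture for 3- and 4-manifolds, \emph{Acta Math.} 125 (1970).
\end{thebibliography}

\end{document}
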